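\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[mathscr]{eucal}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bK{\mathbb{K}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cL{\mathscr{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\sX{\mathscr{X}}
\def\ii{\mathrm{i}}
\def\ev{\mathrm{ev}}

\title{Contact loci and fixed points of the symplectic monodromy}
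\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a degeneration of non-uniruled projective manifolds, we prove that the $m$-th contact locus is non-empty if and only if every Hamiltonian perturbation of the monodromy has a point fixed by its $m$-th iterate. The equivalence holds in each free homotopy class separately, and the central fiber is arbitrary. This is a necessary and sufficient symplectic criterion for the existence of a rational point over $\bC((t))$. We deduce that, for a smooth projective morphism with non-uniruled fibers, whether a $\bC((t))$-point of the base lifts depends only on its free homotopy class as a loop.
\end{abstract}

\maketitle

\section{Introduction and main results}

Arcs on a degeneration behave like periodic points of its monodromy. The first precise statement of this kind is the formula of Denef and Loeser \cite{DL}, which expresses the Lefschetz numbers of the monodromy as Euler characteristics of contact loci. Nicaise and Sebag \cite{NS} proved a version for smooth proper varieties over $\bC((t))$. It shows that such a variety has a rational point as soon as its monodromy has non-zero Lefschetz number. The converse fails already for elliptic curves, so a finer invariant is needed to detect rational points.

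Seidel pointed to symplectic topology, see \cite[Remark 2.7]{DL}. For an isolated hypersurface singularity, McLean \cite{McL} showed that the Floer cohomology of the iterates of the monodromy recovers the multiplicity, which is the first order at which the contact locus is non-empty. Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BFLN} then conjectured that this Floer cohomology is the compactly supported cohomology of the contact loci. Cases of the conjecture are proved in \cite{BL,LH}, and the same circle of ideas led to the equimultiplicity of $\mu$-constant families \cite{FP}. These results concern Milnor fibers, which are exact symplectic manifolds.

Here we treat the existence question for projective degenerations. We show that, if the fibers are not uniruled, arcs account exactly for the classes of periodic orbits that no Hamiltonian perturbation can remove.

Let $X$ be a smooth complex projective variety of dimension $d$, and let
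$$f\colon X\to B$$
be a surjective morphism with connected fibers onto a smooth curve. Fix a point $o\in B$, and a holomorphic coordinate $t$ identifying a neighborhood of $o$ with $\Delta=\{|t|<2\}$, such that $f$ is smooth over $\Delta^*=\Delta\setminus\{0\}$. Over $\Delta$ we regard $f$ as a function, with fibers $X_t$. For $m>0$ the {\it $m$-th contact locus} is
$$\sX_m(f)=\{\gamma\in\cL_m(X)\mid f(\gamma)\equiv t^m \pmod{t^{m+1}}\},$$
where $\cL_m(X)$ is the variety of $m$-jets. An {\it arc of order $m$} is a holomorphic germ $\gamma\colon(\bC,0)\to X$ with $f(\gamma(t))=t^m$. Since $X$ is smooth, the following are equivalent: $\sX_m(f)$ is non-empty; there is an arc of order $m$; the generic fiber of $f$ has a point over $\bC((t^{1/m}))$.

Let $P=\{|f|=1\}$. It is a deformation retract of $f^{-1}(\Delta^*)$, and $\theta=\arg f\colon P\to S^1$ is a fiber bundle. The restriction of an arc of order $m$ to a small circle defines a free homotopy class of loops in $P$, of degree $m$ over $S^1$. We call it the {\it class of the arc}.

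Let $L$ be an ample line bundle on $X$, and $\omega$ a K\"ahler form in the class $c_1(L)$. For a smooth function $G\colon P\to\bR$ put
$$\omega_G=\omega|_P+d(G\,d\theta).$$
The kernel of $\omega_G$ is spanned by a unique vector field on which $d\theta$ equals $1$. We call its trajectories the {\it orbits} of $\omega_G$; closed orbits need not be simple. Its time-$2\pi$ flow is a symplectomorphism $\phi_G$ of $X_1$, and the closed orbits of degree $m$ correspond to the fixed points of $\phi_G^m$. The map $\phi=\phi_0$ is the {\it symplectic monodromy}. As $G$ varies, $\phi_G$ runs through all the maps Hamiltonian isotopic to $\phi$.

Our main result is:

\begin{theorem}\label{main}
Let $f\colon X\to B$ be as above and let $m>0$.

(i) There is a function $G$ such that every closed orbit of $\omega_G$ of degree $m$ lies in the class of an arc of order $m$.

(ii) Assume that the smooth fibers of $f$ are not uniruled. Then for every $G$, the class of every arc of order $m$ contains a closed orbit of $\omega_G$.

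In particular, if the smooth fibers are not uniruled, then
$$\sX_m(f)\neq\emptyset\quad\Longleftrightarrow\quad \psi^m\text{ has a fixed point for every $\psi$ Hamiltonian isotopic to }\phi.$$
\end{theorem}

The hypothesis holds for Calabi--Yau manifolds, for manifolds of general type, and whenever the Kodaira dimension is non-negative. For $m=1$, the classes in question are the conjugacy classes of sections of $\pi_1(P)\to\bZ$. Thus, in analogy with Grothendieck's section conjecture, the theorem determines which of these sections come from rational points. It also shows that the smallest multiplicity of a component of $X_0$ and the greatest common divisor of the multiplicities, on any normal crossings model, depend only on the Hamiltonian isotopy class of $\phi$.

\begin{example}
(i) Let $X_0$ be a Kodaira fiber of type $I_k$, with $k>0$. All the Lefschetz numbers vanish, and there are infinitely many classes of degree one. Exactly $k$ of them, one for each component of $X_0$, contain a closed orbit of every $\omega_G$.

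(ii) Let $\mu_k$ act on $E\times\bP^1$, faithfully by translations on an elliptic curve $E$, and by rotations on $\bP^1$. Let $f$ be the projection of the quotient to $\bP^1/\mu_k$. Then $\sX_m(f)\ne\emptyset$ if and only if $k$ divides $m$. The monodromy is a translation, so it is isotopic to the identity through symplectomorphisms. Hence Hamiltonian isotopies cannot be replaced by symplectic or smooth ones in the theorem.
\end{example}

Theorem \ref{main} has consequences in which no symplectic form appears. Let $\bK=\bC((t))$ and let $T$ be a smooth complex variety. A convergent point $\gamma\in T(\bK)$ restricts to a loop on a small circle, and so it has a free homotopy class $[\gamma]$ in $T(\bC)$. We will see that this definition extends to all of $T(\bK)$ by $t$-adic continuity. The following is a homotopy lifting property for $\bK$-points.

\begin{theorem}\label{lift}
Let $\pi\colon Y\to T$ be a smooth projective morphism of smooth complex varieties, with connected non-uniruled fibers. Let $y\in Y(\bK)$ and $\gamma\in T(\bK)$ be such that $[\gamma]=[\pi(y)]$. Then there is $y'\in Y(\bK)$ with
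$$\pi(y')=\gamma\quad\text{and}\quad [y']=[y].$$
In particular, the image of $Y(\bK)\to T(\bK)$ is a union of free homotopy classes.
\end{theorem}

Let $\overline T$ be a smooth compactification of $T$ whose boundary $\bigcup_jD_j$ has simple normal crossings. A point of $T(\bK)$ is then an arc on $\overline T$.

\begin{corollary}\label{cont}
In the situation of Theorem \ref{lift}, whether $\gamma\in T(\bK)$ lifts to $Y(\bK)$ depends only on its contact orders with the $D_j$ and on the connected stratum of $\overline T$ that contains its center.
\end{corollary}

The criteria for local solubility in \cite{De,LSS} pass through birational modifications of the base, on which $\pi$ becomes toroidal. In Corollary \ref{cont} any normal crossings compactification will do. For classes of finite order no condition on the fibers is needed:

\begin{proposition}\label{finite}
Let $\pi\colon Y\to T$ be a smooth projective morphism of smooth complex varieties, with non-empty connected fibers. If $\gamma\in T(\bK)$ and $[\gamma]$ has finite order $e$ in $\pi_1(T(\bC))$, then $\gamma$ lifts to $Y(\bC((t^{1/e})))$. In particular, if $T(\bC)$ is simply connected, then $Y(\bK)\to T(\bK)$ is surjective.
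\end{proposition}

\begin{rem}
Part (i) of Theorem \ref{main} is in essence known. Symplectic models of the monodromy with explicit fixed points are constructed in \cite{McL,FP}, and used for projective degenerations in \cite{BH}. We include a short direct proof. The new statement is (ii). Sections of projective families over $\bP^1$ have been produced by symplectic methods when there is no singular fiber \cite{Se,McD}, or at most one \cite{Pi}.

For (ii) we do not use Floer cohomology. We close up a local section to a sphere using Gromov's graph construction \cite{Gro}, and we insert the perturbation $G$ on a long neck, a classical way of finding periodic orbits. The point is that the neck can be placed arbitrarily close to the central fiber at a bounded cost in area. If the section has minimal contact with a suitable adjoint divisor, it is rigid enough to survive this operation. The use of the canonical class to make arcs rigid is inspired by \cite{dFD}.
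\end{rem}

We do not prove an isomorphism of cohomology groups in the projective setting. Also, our proof of (ii) uses the hypothesis on the fibers in an essential way, and we leave the remaining case open:

\begin{conjecture}
Theorem \ref{main}(ii) holds for uniruled fibers too.
\end{conjecture}

\section{Proof of the main results}

We use freely Gromov compactness, removal of singularities and the monotonicity lemma for holomorphic curves, see \cite{Gro,MS}. What we need from virtual techniques is collected in the Appendix.

\begin{lemma}\label{moser}
Let $\theta\colon P\to S^1$ be a fiber bundle with closed fibers. Let $\Omega_\tau$, $\tau\in[0,1]$, be a smooth path of cohomologous closed $2$-forms on $P$ which are non-degenerate on the fibers. Then there are a fiber-preserving isotopy $\Psi_\tau$ with $\Psi_0=\mathrm{id}$, and a function $g$, such that $\Psi_1^*\Omega_1=\Omega_0+d(g\,d\theta)$.
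\end{lemma}
\begin{proof}
This is Moser's argument. Write $\dot\Omega_\tau=d\alpha_\tau$. Let $v_\tau$ be the vector field tangent to the fibers for which $\alpha_\tau+\iota_{v_\tau}\Omega_\tau$ vanishes on the fibers. This $1$-form equals $g_\tau d\theta$ for some function $g_\tau$. The flow $\Psi_\tau$ of $v_\tau$ satisfies $\frac{d}{d\tau}\Psi_\tau^*\Omega_\tau=d((g_\tau\circ\Psi_\tau)\,d\theta)$, and we integrate in $\tau$.
\end{proof}

Thus $\Psi_1$ matches the forms $\Omega_1+d(G\,d\theta)$ with the forms $\Omega_0+d(G\,d\theta)$, and it preserves free homotopy classes. Closed forms which are K\"ahler on the fibers and lie in a fixed class make up a convex set. Hence the assertions of Theorem \ref{main} are unchanged if we replace $\omega|_P$ by any closed form which is K\"ahler on the fibers and represents a positive multiple of $c_1(L)|_P$. They are also unchanged if we replace the circle $|t|=1$ by a smaller one.

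\begin{lemma}\label{model}
Let $X^\circ\to B^\circ$ be a smooth projective morphism with connected fibers onto a dense open subset of $B$, and let $L^\circ$ be relatively ample. Then, after rescaling $t$, there are $f\colon X\to B$ and $L$ as in the introduction such that $X=X^\circ$ over a dense open subset of $B$ containing $\Delta^*$, the support of $X_0$ has simple normal crossings, and $c_1(L)|_P$ is a positive multiple of $c_1(L^\circ)|_P$.
\end{lemma}
\begin{proof}
Shrink $B^\circ$ so that it is affine and does not contain $o$. Embed $X^\circ$ in $\bP^N\times B^\circ$ by a power of $L^\circ$, and take the closure in $\bP^N\times B$. By Hironaka, blowing up centers over $B\setminus B^\circ$ makes this closure smooth and the fiber over $o$ a divisor with simple normal crossings support. For $L$ take the pullback of a high power of $\mathcal O(1)\boxtimes\mathcal O(o)$, twisted by a relatively ample exceptional divisor.
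\end{proof}

By properness, the arcs of order $m$ and their classes do not depend on the choice of the model $X$.

\begin{lemma}\label{orth}
Assume that the components $E_j$ of $X_0$ have simple normal crossings, and let $\kappa>0$. There is a K\"ahler form in $c_1(L)$ such that, at each point of $E_j\cap E_k$ with $j\ne k$, the Hermitian product of unit conormal vectors of $E_j$ and $E_k$ has absolute value $<\kappa$.
\end{lemma}
\begin{proof}
Let $\sigma_j$ be the canonical section of $\mathcal O(E_j)$. Choose a Hermitian metric on this bundle, with Chern connection $\nabla$ and curvature $\Theta_j$. For $\delta>0$ we have
$$\ii\partial\bar\partial\log(\delta+|\sigma_j|^2)=\frac{\delta}{(\delta+|\sigma_j|^2)^2}\,\ii\langle\nabla\sigma_j,\nabla\sigma_j\rangle-\frac{|\sigma_j|^2}{\delta+|\sigma_j|^2}\,\ii\Theta_j .$$
Hence for a small $\epsilon>0$, which we fix, the form $\omega+\epsilon\sum_j\ii\partial\bar\partial\log(\delta+|\sigma_j|^2)$ is $\ge\omega/2$ for all $\delta$. Let $g$ be its Hermitian metric. Below, $\delta$ is small and $C$ denotes constants independent of $\delta$ and of the point $p\in E_j\cap E_k$.

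Let $I$ be the set of $l$ with $|\sigma_l(p)|^2\le\delta^{1/2}$. For $l\notin I$ the first coefficient in the formula above is at most $1$. So at $p$
$$g=g'+\sum_{l\in I}a_l|e_l|^2,$$
where $g'$ is uniformly comparable with a fixed metric, $e_l$ is the covector $\nabla\sigma_l$ in a unitary frame, $a_l\ge0$, and $a_j=a_k$ is a fixed positive multiple of $1/\delta$. By transversality and compactness there is a vector $w$ with $|w|_{g'}\le C$, $e_k(w)=1$, and $e_l(w)=0$ for the other $l\in I$. In particular $|e_k|_g\ge(C+a_k)^{-1/2}$.

Let $v$ be the vector with $g(\cdot,v)=e_j$. Then $0=e_j(w)=g'(w,v)+a_k\overline{e_k(v)}$. Therefore
$$|\langle e_k,e_j\rangle_g|=|e_k(v)|\le Ca_k^{-1}|v|_g\le Ca_k^{-1}(C+a_k)^{1/2}\,|e_j|_g\,|e_k|_g .$$
The last coefficient tends to $0$ with $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Lemmas \ref{moser}--\ref{orth} we may assume that $X_0$ has simple normal crossings support and that $\omega$ is as in Lemma \ref{orth}, with $\kappa<1/(2dm)$. It suffices to show that, for small $r$, each closed orbit of degree $m$ of the restriction of $\omega$ to $\{|f|=r\}$ is in the class of an arc.

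Cover $X_0$ by finitely many small coordinate polydiscs, in each of which $f=z_1^{m_1}\cdots z_k^{m_k}$ and the covectors $\zeta_j=m_j\,dz_j/z_j$ satisfy $|\langle\zeta_j,\zeta_l\rangle|\le\kappa|\zeta_j||\zeta_l|$ for $j\ne l$. Put $\xi=df/f=\sum\zeta_j$ and $\mu=\max|\zeta_j|$. Then
$$|\xi|^2\ge(1-d\kappa)\sum_j|\zeta_j|^2\ge\mu^2/2 .$$
The orbits are the trajectories of the vector field $v$ which is orthogonal to the fibers and satisfies $\xi(v)=\ii$. Its length $1/|\xi|$ tends to $0$ uniformly with $r$. So for small $r$ each closed orbit of degree $m$ lies in one of the polydiscs. There
$$m_j\frac{d\arg z_j}{d\theta}=\operatorname{Im}\zeta_j(v)=\frac{\operatorname{Re}\langle\zeta_j,\xi\rangle}{|\xi|^2}\ge-2d\kappa>-\frac1m .$$
Hence the winding number $n_j$ of $z_j$ along the orbit is $>-1$, that is, $n_j\ge0$. Also $\sum m_jn_j=m$. For suitable constants $c_j\ne0$, the formulas $z_j=c_jt^{n_j}$ for $j\le k$ and $z_j=0$ for $j>k$ define an arc of order $m$ in the polydisc. It has the same winding numbers as the orbit, hence the same class.
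\end{proof}

We now prepare the proof of (ii) for $m=1$. Until the end of that proof, the smooth fibers are not uniruled, the function $G$ is fixed, and $c$ is the class of some germ of a section of $f$ at $o$. We denote by $J$ the complex structure of $X$. Write $t=e^{s+\ii\theta}$. Over $\Delta^*$, let $V$ be the lift of $\partial_s$ orthogonal to the fibers, and put $R=\omega(V,JV)>0$. The flow of $V$ defines a retraction
$$q\colon\{0<|f|\le1\}\to P .$$

\begin{lemma}\label{bounded}
There is a bounded smooth function $F$ on $\{0<|f|\le1\}$ such that
$$\omega+d(F\,d\theta)=q^*\omega_G\quad\text{and}\quad V(F)=-R .$$
\end{lemma}
\begin{proof}
Let $H$ be the function with $V(H)=R$ and $H|_P=0$. Up to a constant factor, $R=|f|^2/|df|^2$. By the \L ojasiewicz gradient inequality and the compactness of $X_0$, we have $R\le Ce^{\alpha s}$ for some $C,\alpha>0$. Hence $H$ is bounded.

We have $\iota_V\omega=R\,d\theta=\iota_Vd(H\,d\theta)$. So the closed form $\omega-d(H\,d\theta)$ has $V$ in its kernel, and it is the pullback by $q$ of its restriction to $P$, which is $\omega|_P$. Take $F=G\circ q-H$.
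\end{proof}

We fix the constant
$$A=1+4\pi\sup|F| .$$
It will bound all the areas that occur. We next choose a section adapted to $A$.

Let $Z\subset X$ be the union of the rational curves which are contained in fibers of $f$ and have $L$-degree at most $A$. These curves form a bounded family, and the components of their limits are curves of the same kind. So $Z$ is Zariski closed. Since the smooth fibers are not uniruled, $Z\ne X$.

Fix an integer $a>A+1$. A non-uniruled projective manifold has pseudo-effective canonical class \cite[Corollary 0.3]{BDPP}. Hence $K_X^{\otimes a}\otimes L$ is big on $X_t$ for $t\in\Delta^*$. One of its powers therefore has non-zero sections on uncountably many fibers, and so has non-zero direct image. We obtain $l>0$ and a holomorphic section
$$0\neq\sigma\in H^0\bigl(f^{-1}(\Delta),(K_X^{\otimes a}\otimes L)^{\otimes l}\bigr).$$

Among the germs of sections in the class $c$, choose $\gamma_0$ for which the vanishing order $k_0$ of $\sigma\circ\gamma_0$ at $0$ is minimal. The map $f$ is a submersion along any section, so there are local coordinates $(t,x)\in\bC\times\bC^{d-1}$ in which $f=t$ and $\gamma_0=\{x=0\}$. Translating $x$ by a small general constant preserves the class, does not increase the order, and moves the section out of $Z\cup\{\sigma=0\}$. Thus $k_0$ is finite, and we may assume that $\gamma_0$ is not contained in $Z$.

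Let $U$ be a ball in these coordinates, centered at $p=\gamma_0(0)=(0,0)$. Let $U'$ be a smaller concentric ball, and write $\omega=d\eta$ on $U$. By the monotonicity lemma there is $a_0\in(0,1)$ such that every holomorphic disc with boundary in $U'$ and area $<a_0$ lies in $U$. Choose $r\in(0,1/5)$, and then $b>0$, so small that:
\begin{itemize}
\item[(a)] $\{|t|\le5r,\ |x|\le b\}\subset U'$, and $\sigma\circ\gamma_0$ has no zero with $0<|t|\le4r$;
\item[(b)] the set $N=\{r\le|t|\le4r,\ |x|\le b\}$ is disjoint from $Z\cup\{\sigma=0\}$;
\item[(c)] every holomorphic section $\gamma\colon\{r<|t|<3r\}\to N$ satisfies $\bigl|\oint_{|t|=2r}\gamma^*\eta\bigr|<a_0$.
\end{itemize}
Condition (c) can be achieved since, by the Cauchy estimates, the loop has length $O(r+b)$.

Let $\cB$ be the set of holomorphic sections $\gamma$ of $f$ over $\{|t|\le4r\}$, of Sobolev class $W^{2,2}$, which map $\{r\le|t|\le4r\}$ into $N\cap\{|x|<b\}$. They all lie in the class $c$. Let $\cH$ be the Hilbert space of holomorphic $W^{2,2}$-maps $\{|t|\le4r\}\to\bC^{d-1}$. For $\gamma\in\cB$, split the Laurent series of $x\circ\gamma$ on the annulus as
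$$x\circ\gamma=\Phi(\gamma)+y_\gamma ,$$
where $\Phi(\gamma)\in\cH$, and $y_\gamma$ is holomorphic on $\{|t|\ge r\}\cup\{\infty\}$ and vanishes at $\infty$. By the {\it area} of $\gamma$ we mean $\int_{|t|\le2r}\gamma^*\omega$.

\begin{lemma}\label{countable}
There is $h\in\cH$ with $\sup|h|<b/2$ such that only countably many $\gamma\in\Phi^{-1}(h)$ have area at most $A$.
\end{lemma}
\begin{proof}
The $\bar\partial$-operator of a vector bundle on a closed disc, without boundary conditions, is surjective. So $\cB$ is a separable Hilbert manifold, whose tangent space at $\gamma$ consists of the holomorphic $W^{2,2}$-sections of $\gamma^*T_{X/B}$. The map $\Phi\colon\cB\to\cH$ is smooth. Let $\cE$ be the vector bundle on $\bP^1$ obtained by gluing $\gamma^*T_{X/B}$ to the trivial bundle over $\{|t|>r\}\cup\{\infty\}$, by means of the frame $\partial/\partial x$. The kernel and cokernel of $d\Phi_\gamma$ are $H^0$ and $H^1$ of $\cE(-\infty)$. Thus $\Phi$ is a Fredholm map, of complex index
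$$\deg\cE=-K_X\cdot\langle\gamma\rangle .$$
Here $\langle\gamma\rangle\in H_2(X,\bZ)$ is the class of the sphere obtained by closing up the disc $\gamma$ inside $U$.

The boundary loops of $\gamma$ and $\gamma_0$ are homotopic in $N$, where $\sigma$ has no zero, and $\langle\gamma_0\rangle=0$. Therefore the number of zeros of $\sigma\circ\gamma$ is
$$k_0+l\,(aK_X+L)\cdot\langle\gamma\rangle .$$
By the minimality of $k_0$ this number is at least $k_0$. If $\gamma$ has area at most $A$, it follows that
$$a\deg\cE\le L\cdot\langle\gamma\rangle=\int_{|t|\le2r}\gamma^*\omega-\oint_{|t|=2r}\gamma^*\eta<A+1<a .$$
So the index of $\Phi$ at such a section is at most $0$.

By the Sard--Smale theorem, $\Phi$ has a regular value $h$ with $\sup|h|<b/2$. The sections of area at most $A$ in $\Phi^{-1}(h)$ are then isolated points of $\Phi^{-1}(h)$, and there are only countably many isolated points.
\end{proof}

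We fix such an $h$, and a number $0<\varepsilon<\min\{b/2,r/2\}$ such that
\begin{equation}\label{eps}
\sup_{|t|\ge r}|y_\gamma|\ne\varepsilon\quad\text{for every $\gamma\in\Phi^{-1}(h)$ of area at most }A.
\end{equation}

We now insert the perturbation. It depends on numbers $0<\rho<r/2$ and $\Lambda>0$, and on a smooth function $\beta(s)$ with values in $[0,1]$ and compact support in $(-\infty,\log\rho)$. We require that $\beta=1$ on a closed interval of length one and that $\int|\beta'|\,ds=2$. For $\tau\in[0,1]$ put
$$\Omega_\tau=\omega+\tau\,d(\beta F\,d\theta),\qquad\lambda_\tau=1+\tau\Lambda\beta .$$
The form $\Omega_\tau$ is defined on all of $X$ and agrees with $\omega$ on the fibers. By Lemma \ref{bounded},
\begin{equation}\label{curv}
\iota_V\Omega_\tau=R_\tau\,d\theta,\qquad R_\tau=(1-\tau\beta)R+\tau\beta'F\ge-|\beta'|\sup|F| .
\end{equation}
Over $\Delta^*$, let $W_\tau$ be the lift of $\partial_\theta$ which is $\Omega_\tau$-orthogonal to the fibers. Define an almost complex structure $J_\tau$ by
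$$J_\tau=J\ \text{ on the fibers},\qquad J_\tau V=\lambda_\tau W_\tau .$$
It equals $J$ outside the support of $\beta$, so it extends to $X$, and $J_0=J$. The map $f$ is holomorphic for $J_\tau$ and for the complex structure $j_\tau$ on $B$ given by $j_\tau\partial_s=\lambda_\tau\partial_\theta$. The disc $(\Delta,j_\tau)$ has the holomorphic coordinate $w_\tau=e^{\tilde s+\ii\theta}$, where $d\tilde s=\lambda_\tau\,ds$. We normalize it so that $w_\tau=t$ for $|t|\ge\rho$.

Let $\gamma$ be a $(j_\tau,J_\tau)$-holomorphic section. The vectors $\partial_s\gamma-V$ and $\partial_\theta\gamma-W_\tau$ are tangent to the fibers, and $J(\partial_s\gamma-V)=\lambda_\tau(\partial_\theta\gamma-W_\tau)$. Hence
\begin{equation}\label{energy}
\gamma^*\Omega_\tau=\bigl(\lambda_\tau|\partial_\theta\gamma-W_\tau|^2+R_\tau\bigr)\,ds\wedge d\theta .
\end{equation}

Next we close up the sections to spheres. Let $z$ be the coordinate on $\bP^1$; the regions $|z|>r$ and $|z|\ge r$ are understood to contain $\infty$. Choose smooth functions $\chi,\chi_1\colon\bP^1\to[0,1]$, with $\chi$ equal to $1$ on $|z|\le3r$ and supported in $|z|<4r$, and $\chi_1$ equal to $1$ on $|z|\le2r$ and supported in $|z|<3r$. Define
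$$u_0\colon\bP^1\to U',\qquad u_0(z)=\chi(z)\cdot(z,h(z)).$$
Let $\nu(z,\cdot)$ be the form $\bar\partial u_0(z)$, regarded as constant in the coordinates of $U$, and multiplied by a cutoff function on $X$ equal to $1$ on $U'$ and supported in $U$. It vanishes for $|z|\le3r$. Consider the equation
\begin{equation}\label{CR}
\bar\partial_{J_{\tau\chi_1(z)}}u=\nu(z,u)
\end{equation}
for maps $u\colon\bP^1\to X$.

By Gromov's graph construction, the graphs of the solutions are the holomorphic sections of $\bP^1\times X\to\bP^1$ for an almost complex structure $\hat J_\tau$. This structure makes the projection holomorphic and restricts to $J_{\tau\chi_1(z)}$ on $\{z\}\times X$. Since $J_\tau$ differs from $J$ only on a compact set where $f$ is a submersion, all the $\hat J_\tau$ are tamed by
$$\omega+C_1f^*\omega_B+C_2\,\omega_{\bP^1}\qquad(C_2\gg C_1\gg0),$$
where $\omega_B$ and $\omega_{\bP^1}$ are area forms.

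Let $\cM$ be the compact space of pairs consisting of $\tau\in[0,1]$ and a $\hat J_\tau$-holomorphic stable map of genus zero, with one marked point, in the class $[\bP^1\times\mathrm{pt}]$. Let $\ev\colon\cM\to\bP^1\times X$ be the evaluation map. Each element of $\cM$ has a main component, which is the graph of a solution $u$ of \eqref{CR}. The other components lie in fibers $\{z\}\times X$, and we call them bubbles. The classes of $u$ and of the bubbles add up to zero in $H_2(X,\bZ)$.

Let $\cN\subset\ev^{-1}(\infty,p)$ be the set of the elements that have no bubble over $|z|>r$ and satisfy
$$u(z)\in U\quad\text{and}\quad|u(z)-u_0(z)|\le\varepsilon\qquad\text{for }|z|\ge r .$$
For such an element, $|f(u(z))|\ge r-\varepsilon>\rho$ when $r\le|z|\le3r$, so all the $J_\tau$ equal $J$ at $u(z)$. Consequently $u$ is $J_\tau$-holomorphic on $|z|<3r$, and $u-u_0$ is a holomorphic function on $|z|>r$ which vanishes at $\infty$.

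\begin{lemma}\label{apriori}
The set $\cN$ is compact, and each of its elements has the following properties.

(i) The bubbles lie in fibers of $f$, and $\gamma=u\circ w_\tau$ is a section of $f$ over $|t|<3r$.

(ii) If $\Sigma$ is the total $\omega$-area of the bubbles, then
$$\int_{\rho\le|t|\le2r}\gamma^*\omega\ +\ \Sigma\ +\int_{0<|t|<\rho}\lambda_\tau|\partial_\theta\gamma-W_\tau|^2\,ds\,d\theta\ \le\ A .$$

(iii) There is no bubble over $|z|=r$.
\end{lemma}
\begin{proof}
Along a sequence in $\cN$, the holomorphic functions $u-u_0$ on $|z|>r$ are bounded by $\varepsilon$. So no bubble forms over this region, and the bound holds for the main component of the limit. Thus $\cN$ is closed in $\cM$.

(i) The images under $f$ of the main component and of the bubbles have total degree zero over $B$. A point of $B$ outside $\{|t|\le5r\}$ has preimages only on the bubbles and on the part $|z|<r$ of the main component. There the maps to $B$ are holomorphic for a complex structure inducing the usual orientation, so local degrees are positive. It follows that $f$ is constant on each bubble and that $f\circ u$ takes its values in $\{|t|\le5r\}$.

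The functions $w_\tau(f(u))-z$ on $|z|<3r$, and $f(u)-\chi(z)z$ on $|z|>r$, are holomorphic and agree on the overlap. The second one vanishes at $\infty$. Hence both are zero, which proves (i).

(ii) The part $|z|\ge2r$ of $u$ lies in $U$, the total class is zero, and $\Omega_\tau-\omega$ has a primitive which vanishes over $|t|\ge\rho$. By Stokes' theorem and (c),
\begin{equation}\label{stokes}
\int_{|t|\le2r}\gamma^*\Omega_\tau+\Sigma=\oint_{|t|=2r}\gamma^*\eta<a_0<1 .
\end{equation}
By \eqref{curv}, the integral of $R_\tau$ along $\gamma$ over $0<|t|<\rho$ is at least $-4\pi\sup|F|$. Now use \eqref{energy}.

(iii) A tree of bubbles over a point with $|z|=r$ does not carry the marked point. By stability, it has a non-constant component passing through $u(z)\in N$. By (i) and (ii), its image is a rational curve of degree at most $A$ in a fiber of $f$. This contradicts $N\cap Z=\emptyset$.
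\end{proof}

\begin{lemma}\label{open}
If $\rho$ is small enough then, for all choices of $\beta$ and $\Lambda$, the set $\cN$ is open in $\ev^{-1}(\infty,p)$.
\end{lemma}
\begin{proof}
By Lemma \ref{apriori}(iii), an element of $\cN$ has no bubble over the compact set $|z|\ge r$. The same then holds for nearby elements of $\cM$, and their main components are uniformly close to $u$ on that set. So it is enough to show that, for small $\rho$, every element of $\cN$ satisfies $\sup_{|z|\ge r}|u-u_0|<\varepsilon$.

Suppose not. Then there are $\rho_k\to0$, data $\beta_k,\Lambda_k$, and elements of the corresponding sets $\cN$ for which this supremum equals $\varepsilon$. Let $\gamma_k$ be the sections given by Lemma \ref{apriori}. They are $J$-holomorphic over $\rho_k<|t|<3r$, and their areas over $\rho_k\le|t|\le2r$ are at most $A$. Over $r\le|t|<3r$ we have $x\circ\gamma_k=h+y_k$, where $y_k$ is holomorphic on $|t|\ge r$ and vanishes at $\infty$. By the maximum principle, $\max_{|t|=r}|y_k|=\varepsilon$.

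Pass to a subsequence such that the $y_k$ converge locally uniformly on $|t|>r$, and the $\gamma_k$ converge in the sense of Gromov over the compact subsets of $0<|t|<3r$. The limit consists of a holomorphic section $\gamma$ and of bubbles in fibers of $f$, with total area at most $A$ over $|t|\le2r$. The singularity of $\gamma$ at $0$ is removable. As in Lemma \ref{apriori}(iii), a bubble over $|t|=r$ would give a point of $N\cap Z$. So the convergence is uniform on this circle.

Let $y$ be the limit of the $y_k$, and extend $\gamma$ to $|t|\le4r$ by the formula $x\circ\gamma=h+y$. We obtain an element of $\Phi^{-1}(h)$ of area at most $A$, with $\sup|y_\gamma|=\varepsilon$. This contradicts \eqref{eps}.
\end{proof}

\begin{lemma}\label{start}
The only element of $\cN$ with $\tau=0$ is the graph of $u_0$, marked at $\infty$. It is regular, and the restriction of $\ev$ to $\{\tau=0\}$ is a local diffeomorphism at this point.
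\end{lemma}
\begin{proof}
For $\tau=0$, both terms on the left of \eqref{stokes} are non-negative and $\Sigma$ is an integer. So there are no bubbles, and the disc $|z|\le2r$ has area $<a_0$. By the choice of $a_0$, its image lies in $U$. Then $u-u_0$ is holomorphic on $\bP^1$ and vanishes at $\infty$, so $u=u_0$.

Near $u_0$, equation \eqref{CR} reads $\bar\partial(u-u_0)=0$ for maps $\bP^1\to\bC^d$. This operator is surjective, and its kernel consists of the constants $v\in\bC^d$. The evaluation map is $(z,v)\mapsto(z,u_0(z)+v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let first $m=1$. Fix $\rho$ as in Lemma \ref{open}, and fix $\beta$. By Lemmas \ref{apriori}--\ref{start}, Proposition \ref{persist} of the Appendix applies to $\cN$ for every $\Lambda$. It gives an element of $\cN$ with $\tau=1$. Let $\gamma_\Lambda$ be its section. By Lemma \ref{apriori}(ii), the interval of length one on which $\beta=1$ contains a point $s_\Lambda$ such that the loop $\ell_\Lambda(\theta)=\gamma_\Lambda(e^{s_\Lambda+\ii\theta})$ satisfies
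$$\int_0^{2\pi}|\ell_\Lambda'-W_1(\ell_\Lambda)|^2\,d\theta\le A/\Lambda .$$
The section $\gamma_\Lambda$ is a homotopy in $f^{-1}(\Delta^*)$ from $\ell_\Lambda$ to a loop of degree one in $N$. So $\ell_\Lambda$ lies in the class $c$.

The vector field $W_1$ does not depend on $\Lambda$, and the loops stay in a fixed compact subset of $f^{-1}(\Delta^*)$. They are therefore bounded in $W^{1,2}$. As $\Lambda\to\infty$, a subsequence converges uniformly to a closed trajectory of $W_1$ in the class $c$, lying over the same interval. There $\Omega_1=q^*\omega_G$ by Lemma \ref{bounded}. Hence $q$ maps this trajectory to a closed orbit of $\omega_G$ in the class $c$.

Now let $m$ be arbitrary. Choose a finite cover $B'\to B$ with a point $o'$ over $o$ at which $t=(t')^m$. Apply Lemma \ref{model} to the pullback of the smooth part of $f$. An arc of order $m$ becomes a germ of a section at $o'$. Let $P'\to P$ be the induced $m$-fold cover. By the case $m=1$ and the remarks after Lemma \ref{moser}, the pullback of $\omega_G$ to $P'$ has a closed orbit in the class of this section. Its image in $P$ is the required orbit.
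\end{proof}

We turn to the algebraic statements. Let $T$ be a smooth variety, with a normal crossings compactification $\overline T$. For $\gamma\in T(\bK)$, define $[\gamma]$ as the class of any convergent arc on $\overline T$ with the same center and the same contact orders with the boundary components. The fundamental group of the complement of the boundary in a small polydisc is described by winding numbers. So $[\gamma]$ is well defined, and it is locally constant in $\gamma$ for the $t$-adic topology.

Call a point of $T(\bK)$ {\it algebraic} if it is defined over the algebraic closure of $\bC(t)$ in $\bK$. Such a point is given by a morphism to $T$ from a smooth curve with a point $o$ removed, and so it is convergent. Algebraic points are dense by Hensel's lemma, since $T$ is locally \'etale over an affine space. It follows that $[\gamma]$ is independent of $\overline T$ and is compatible with morphisms.

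\begin{proof}[Proof of Theorem \ref{lift}]
Replacing $y$ by a nearby point, we may assume that it is algebraic. Suppose first that $\gamma$ is algebraic too. By Lemma \ref{model}, the pullbacks of $\pi$ along $\pi(y)$ and along $\gamma$ give two degenerations as in the introduction, and $y$ is a germ of a section of the first one.

A relatively ample line bundle on $Y$ has a Hermitian metric whose Chern form $\Omega$ is K\"ahler on the fibers of $\pi$. Let $\Gamma\colon S^1\times[0,1]\to T(\bC)$ be a smooth homotopy from a small loop of $\pi(y)$ to a small loop of $\gamma$. Trivialize the bundle $\Gamma^*Y$ in the direction of $[0,1]$. Then $\Omega$ induces a path of forms as in Lemma \ref{moser}.

Let $c$ be the class of $y$ in $\Gamma^*Y$. By Theorem \ref{main}(ii), at the first end every form $\Omega+d(G\,d\theta)$ has a closed orbit in $c$. By Lemma \ref{moser}, the same holds at the second end. By Theorem \ref{main}(i), $c$ is the class of a germ of a section of the second degeneration. This section is a lift $y'$ of $\gamma$ with $[y']=[y]$.

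For general $\gamma$, extend $\pi$ to a morphism $\overline Y\to\overline T$ of normal crossings compactifications. Since $\pi$ is proper, the boundary of $\overline Y$ is the preimage of the boundary of $\overline T$. Let $e$ be the contact order of $\gamma$ with the latter. If an arc agrees with $\gamma$ modulo $t^{e+1}$, then each of its lifts has contact order at most $e$ with the boundary of $\overline Y$. So the class of such a lift depends only on its reduction modulo $t^{e+1}$.

Apply Greenberg's theorem \cite{Gre} to the $\bC[[t]]$-scheme $\gamma^*\overline Y$. It gives $e'>e$ such that every point modulo $t^{e'}$ is congruent modulo $t^{e+1}$ to a $\bC[[t]]$-point. Choose an algebraic point of $T(\bK)$ which agrees with $\gamma$ modulo $t^{e'}$. It has a lift in the class $[y]$ by the first part, and this lift is a point of $\gamma^*\overline Y$ modulo $t^{e'}$. The resulting $\bC[[t]]$-point is the required $y'$.
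\end{proof}

\begin{proof}[Proof of Corollary \ref{cont}]
When the contact orders are fixed, $[\gamma]$ is locally constant as the center moves in a stratum. Apply Theorem \ref{lift}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Replacing $\gamma(t)$ by $\gamma(t^e)$, we may assume that $[\gamma]$ is trivial. By Greenberg's theorem, as above, we may assume that $\gamma$ is algebraic. Choose a homotopy from a constant loop to a small loop of $\gamma$. Over the constant loop, the return maps of the forms $\Omega+d(G\,d\theta)$ are Hamiltonian diffeomorphisms of a closed symplectic manifold. They all have fixed points, by the solution of the Arnold conjecture over $\bQ$ \cite{FO,LT}. By Lemma \ref{moser} and Theorem \ref{main}(i), the pullback of $\pi$ along $\gamma$ has a section.
\end{proof}

\section{Appendix}

We record here a local form of the deformation invariance of Gromov--Witten invariants. Notation from the previous sections is not used.

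Let $M$ be a closed symplectic manifold of real dimension $n$, and let $J_\tau$, $\tau\in[0,1]$, be a smooth path of tame almost complex structures. Fix a class in $H_2(M,\bZ)$. Let $\cM_\tau$ be the space of $J_\tau$-holomorphic stable maps of genus zero in this class, with one marked point. Let $\cM=\bigcup_\tau\cM_\tau$ be the parametrized moduli space, which is compact and Hausdorff, and let $\ev\colon\cM\to M$ be the evaluation map.

Pardon \cite[\S9.3]{Pa} defines virtual fundamental classes $[\cM_\tau]^{\rm vir}$ in the dual of the \v Cech cohomology $\check H^*(\cM_\tau;\bQ)$. We need two of their properties.
\begin{itemize}
\item[(1)] For $\zeta\in\check H^*(\cM;\bQ)$, the pairings of $\zeta$ with $[\cM_0]^{\rm vir}$ and with $[\cM_1]^{\rm vir}$ are equal. This holds because $\cM$ has an implicit atlas with boundary $\cM_0\sqcup\cM_1$, see \cite[\S5 and \S9.3]{Pa}.
\item[(2)] On the open set of regular maps without automorphisms, which is an oriented manifold, $[\cM_0]^{\rm vir}$ restricts to the fundamental class, see \cite[\S7]{IP}.
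\end{itemize}

\begin{proposition}\label{persist}
Let $x\in M$, and let $\cN$ be an open and closed subset of $\ev^{-1}(x)$. Assume that $\cN\cap\cM_0$ consists of a single regular embedded sphere, at which $\ev|_{\cM_0}$ is a local diffeomorphism. Then $\cN\cap\cM_1\ne\emptyset$.
\end{proposition}
\begin{proof}
Suppose that $\cN\cap\cM_1=\emptyset$. Let $O_0\subset\cM_0$ be an open neighborhood of the given sphere, consisting of regular embedded spheres, on which $\ev$ is an open embedding. Since $\cM$ is a normal space, $\cN$ has an open neighborhood $O$ whose closure is disjoint from the closed sets
$$\ev^{-1}(x)\setminus\cN,\qquad\cM_1,\qquad\cM_0\setminus O_0 .$$
Then $x$ does not lie in the compact set $\ev(\partial O)$. Choose an open ball $D$ around $x$ which is disjoint from $\ev(\partial O)$ and contained in $\ev(O\cap\cM_0)$. Put $O'=O\cap\ev^{-1}(D)$.

The map $\ev\colon O'\to D$ is proper. Pull back a generator of $\check H^n_c(D;\bZ)$ to $O'$, and extend it by zero to a class $\zeta\in\check H^n(\cM;\bQ)$. Its restriction to $\cM_1$ is zero. On the other hand, $\ev$ maps $O'\cap\cM_0$ homeomorphically onto $D$. By (2), the pairing of $\zeta$ with $[\cM_0]^{\rm vir}$ is $\pm1$. This contradicts (1).
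\end{proof}

\begin{thebibliography}{BDPP}

\bibitem[BH]{BH} S. Bai, S. Haney, {\it On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720.

\bibitem[BL]{BL} J. de la Bodega, E. de Lorenzo Poza, {\it The arc-Floer conjecture for plane curves}, arXiv:2308.00051.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[BFLN]{BFLN} N. Budur, J. Fern\'andez de Bobadilla, Q. T. L\^e, H. D. Nguyen, {\it Cohomology of contact loci}, J. Differential Geom. 120 (2022), 389--409.

\bibitem[De]{De} J. Denef, {\it Proof of a conjecture of Colliot-Th\'el\`ene and a diophantine excision theorem}, Algebra Number Theory 13 (2019).

\bibitem[DL]{DL} J. Denef, F. Loeser, {\it Lefschetz numbers of iterates of the monodromy and truncated arcs}, Topology 41 (2002).

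\bibitem[dFD]{dFD} T. de Fernex, R. Docampo, {\it Terminal valuations and the Nash problem}, Invent. Math. 203 (2016).

\bibitem[FP]{FP} J. Fern\'andez de Bobadilla, T. Pe\l ka, {\it Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).

\bibitem[FO]{FO} K. Fukaya, K. Ono, {\it Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999), 933--1048.

\bibitem[Gre]{Gre} M. J. Greenberg, {\it Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).

\bibitem[Gro]{Gro} M. Gromov, {\it Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[IP]{IP} E.-N. Ionel, T. H. Parker, {\it Relating VFCs on thin compactifications}, Math. Ann. 375 (2019); arXiv:1807.10326.

\bibitem[LT]{LT} G. Liu, G. Tian, {\it Floer homology and Arnold conjecture}, J. Differential Geom. 49 (1998).

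\bibitem[LH]{LH} E. de Lorenzo Poza, J. Huang, {\it Contact loci of semihomogeneous singularities}, arXiv:2506.18805.

\bibitem[LSS]{LSS} D. Loughran, A. N. Skorobogatov, A. Smeets, {\it Pseudo-split fibres and arithmetic surjectivity}, arXiv:1705.10740.

\bibitem[McD]{McD} D. McDuff, {\it Quantum homology of fibrations over $S^2$}, Internat. J. Math. 11 (2000).

\bibitem[MS]{MS} D. McDuff, D. Salamon, {\it $J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[McL]{McL} M. McLean, {\it Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. 23 (2019).

\bibitem[NS]{NS} J. Nicaise, J. Sebag, {\it Motivic Serre invariants, ramification, and the analytic Milnor fiber}, Invent. Math. 168 (2007).

\bibitem[Pa]{Pa} J. Pardon, {\it An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016); arXiv:1309.2370.

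\bibitem[Pi]{Pi} A. Pieloch, {\it Sections and unirulings of families over $\bP^1$}, arXiv:2110.09494.

\bibitem[Se]{Se} P. Seidel, {\it $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\end{thebibliography}

\end{document}
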